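\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm]{geometry}
\usepackage{mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theo}{Theorem}
\newenvironment{ftheo}{\begin{mdframed}[linewidth=0.25pt,nobreak=true]\begin{theo}}{\end{theo}\end{mdframed}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\lambda}
\newcommand{\So}{S^\circ}
\newcommand{\Sio}{\Sigma^\circ}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

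\begin{document}

\title{WKB Spectral Networks for Arbitrary Spectral Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every reduced meromorphic spectral curve has a WKB spectral network, unique for given initial data, at all phases outside an explicit countable set. At the remaining phases the network exists as a one-sided limit. No assumption is made on the poles or on the ramification, and the base may be closed. Below a given energy, the number of active walls is bounded polynomially and their total multiplicity exponentially, uniformly in the phase. Cubic differentials show that the exponential order is optimal. As a consequence, the Gaiotto--Moore--Neitzke non-abelianization series converges in every rank, including for dense networks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article constructs WKB spectral networks for all meromorphic spectral curves and measures their growth. First, we prove existence and uniqueness, with no hypothesis on the ends or the branching of the curve, and we extend the construction to every phase. Second, we bound the number of walls and their multiplicities in terms of the energy, and show that the bound on multiplicities has the right order. Third, we deduce that non-abelianization converges when the network is infinite.

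\subsection{Scientific context}
Gaiotto, Moore and Neitzke \cite{GMN} associate to a spectral curve and a phase $\theta$ a collection of walls on the base. Walls issue from the branch points, and in rank at least three further walls are born at crossings, as first observed in \cite{BNR}. The process need not stop and its output can be dense. Thus it is not clear that it defines anything, even below a fixed energy.

Two general existence theorems are known. Kuwagaki \cite{Kuw} constructs the network for a dense set of phases when the curve is \emph{strongly GMN}. This requires simple branch points, at least one pole, and poles of order at least two for the associated quadratic differential. Casals and Nho \cite[Theorem 1.(ii)]{CN} construct it for a countable intersection of open dense sets of phases, when the curve is smooth, simply branched and has $O(-1)$ ends, that is, when every difference of sheets has at least a simple pole at every puncture. These hypotheses exclude closed surfaces, punctures at which two sheets have a regular difference, and cyclic covers $\la^n=\varphi$ branched at zeros of $\varphi$ with $n\geq3$. The sets of phases obtained are not known to have positive measure from these statements, and no growth rate is given for the network.

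Non-abelianization has accordingly been treated formally, over a Novikov ring \cite{Kuw}, or under finiteness assumptions on the network \cite{CN,IM}. Dense networks in rank two were studied by Fenyes \cite{Fen}. For cubic differentials, Kidwai and Tahar \cite{KT1,KT2} analyze the set of walls in explicit families, including a dense one. Exponential growth of 4d BPS indices was found in \cite{GLMMN}, and exponential upper bounds are the central condition in the theory of analytic wall-crossing structures of Kontsevich and Soibelman \cite{KS2}.

\subsection{Main results}
Let $C$ be a closed connected Riemann surface, $P\subset C$ a finite and possibly empty set, and $S=C\setminus P$. A \emph{spectral curve} of rank $n\geq 2$ is a curve
\[
\Sigma=\{\la^n+\varphi_1\la^{n-1}+\dots+\varphi_n=0\}\subset T^*S,
\]
where $\varphi_k$ is a meromorphic $k$-differential with poles in $P$ and the discriminant is not identically zero. It may be singular or reducible. Let $D$ be the union of $P$ and the zeros of the discriminant, let $\So=C\setminus D$, and let $\pi:\Sio\to\So$ be the resulting covering. We fix a local system $V$ of finite-dimensional complex vector spaces on $\Sio$.

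A wall of phase $\theta$ is a curve along which a primitive $Z$ of a difference $\la_i-\la_j$ of sheets takes values in $e^{\ii\theta}\R_{>0}$, and $|Z|$ is its \emph{energy}. A spectral network assigns multiplicities $\mu\in\Hom(V_j,V_i)$ to the points of the walls. Finitely many walls are active below each energy, the jumps across walls have trivial product around each point of $\So$, and the multiplicities with which walls leave $D$ are prescribed by an \emph{initial datum}. See Definition \ref{def:network}. In Section \ref{ss:labels} we define a finitely generated group $\Gamma\subset\C$ of relative periods of $\la$. We write $r$ for its rank and
\[
\Theta=\{\theta:\ \Gamma\cap e^{\ii\theta}\R_{>0}\neq\emptyset\}
\]
for its countable set of phases.

\medskip
{\bf A.} Our first result removes the hypotheses on the curve from \cite[Theorem 1.(ii)]{CN} and \cite{Kuw}, and covers all phases.

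\begin{ftheo}[Existence at every phase]\label{thm:exist}
Let $\Sigma$ be any spectral curve, with any $V$ and any initial datum.
\begin{itemize}
\item[(i)] For every $\theta\notin\Theta$ there is exactly one spectral network of phase $\theta$ with this initial datum.
\item[(ii)] For every $\theta_0$, the parallel transport of these networks stabilizes, coefficient by coefficient, as $\theta\to\theta_0$ from either side outside a countable set. Each limit is homotopy invariant and, below any given energy, jumps only across finitely many arcs of walls of phase $\theta_0$.
\item[(iii)] Suppose that $\Sigma$ is smooth over $p\in D\setminus P$, and that $V$ has monodromy $(-1)^{m-1}$ around each point over $p$ of ramification index $m$. Then there is a standard initial datum at $p$ which is flat, that is, has trivial monodromy around $p$.
\end{itemize}
\end{ftheo}

We call the limits in (ii) the \emph{resolved networks} of phases $\theta_0^\pm$. They are the two resolutions of a degenerate network used in \cite{GMN}. At a simple branch point, the datum in (iii) is the usual one, with three walls. At punctures one may take the datum to be zero.

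\medskip
{\bf B.} The network is built as a sum over trees of walls, as in \cite{CN,Kuw}. Let
\[
N_\theta(E)=\sum_{\text{walls }w}\ \sup_{0<s\leq E}\|\mu(w(s))\|
\]
be its total multiplicity below energy $E$, where $w(s)$ is the point of energy $s$ on $w$.

\begin{ftheo}[Growth of spectral networks]\label{thm:growth}
There is a constant $A$ such that, for all $\theta\notin\Theta$ and $E\geq0$:
\begin{itemize}
\item[(i)] At most $e^{A(1+E)}$ trees are born below energy $E$, and each has at most $A(1+E)$ edges.
\item[(ii)] At most $A(1+E)^{r+1}$ walls are active below energy $E$.
\item[(iii)] $N_\theta(E)\leq e^{A(1+E)}$.
\end{itemize}
The exponential order in (i) and (iii) is optimal:
\begin{itemize}
\item[(iv)] Let $\varphi$ be a holomorphic cubic differential with simple zeros on a closed surface of genus at least two. Take $\Sigma=\{\la^3=\varphi\}$, $V=\C$ and the standard datum. For each $\theta\notin\Theta$ there is $c>0$ with $N_\theta(E)\geq e^{cE}$ for all large $E$.
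\end{itemize}
\end{ftheo}

The bound on edges is the \emph{gapped} property of \cite{CN}, now uniform in the phase. Its proof uses their idea of isolating chains of interactions near the branch points. We bound these chains by combining the monotonicity of energy with Gabrielov's finiteness theorem, and so we need no transversality and no perturbation of $\theta$.

\medskip
{\bf C.} The network defines a formal parallel transport $F(\wp,\theta)=\sum_\gamma M_\gamma q^\gamma$ along paths $\wp$ in $\So$, with exponents $\gamma\in\C$. The exponential bound makes it analytic.

\begin{ftheo}[Convergence of non-abelianization]\label{thm:conv}
There is a constant $t_0$, independent of the phase and the path, with the following property. For the network of any phase $\theta\notin\Theta$, and for the resolved networks of any phase $\theta$, the series $\sum_\gamma M_\gamma e^{-\gamma/\hbar}$ converge absolutely and locally uniformly in the disk
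\[
\re(e^{\ii\theta}/\hbar)>t_0.
\]
Their sums define a local system of rank $n\cdot\operatorname{rk}V$ on $\So$. It extends over every point of $D\setminus P$ at which the initial datum is flat.
\end{ftheo}

Let us be precise about the scope of these results. The definition in \cite{CN} restricts vertices to four local types. Like \cite{Kuw}, we allow any number of walls through a point, and we also allow walls to overlap. This is needed in our generality: for $\la^4=z\,dz^4$, two pairs of sheets have the same difference and their walls overlap at every phase. At the vertices considered in \cite{CN} our rule agrees with theirs, up to sign conventions, and Remark \ref{rem:transverse} removes tangencies. We do not claim that varying $\theta$ removes all other multiple crossings. We also do not prove the wall-crossing formula of \cite{GMN} relating $\theta_0^+$ to $\theta_0^-$, nor do we address the Floer-theoretic results of \cite{CN}.

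\medskip
\noindent{\bf Conventions.} The phase $\theta$ ranges over a fixed bounded open interval containing $[0,2\pi]$. Constants, including those in $O(\cdot)$, depend on $\Sigma$, $V$, the initial datum and auxiliary choices. They do not depend on $\theta$ or $E$, except in Section \ref{s:cubic}.

\section{Spectral curves and their walls}\label{s:walls}

Section \ref{ss:pairs} describes the curve near $D$. Labels and walls are introduced in Sections \ref{ss:labels} and \ref{ss:walls}, and Section \ref{ss:finite} bounds the intersections of short pieces of walls.

\subsection{Light and heavy pairs}\label{ss:pairs}
Locally on $\So$ the sheets are holomorphic $1$-forms $\la_1,\dots,\la_n$, and $\la_{ij}=\la_i-\la_j$ has no zeros for $i\neq j$. For $p\in D$, choose a coordinate $z$ centered at $p$ and put $z=u^{n!}$. The sheets are single-valued and meromorphic in $u$, so
\[
\la_{ij}=u^{k_{ij}}h_{ij}(u)\,\frac{du}{u},\qquad k_{ij}\in\Z,\quad h_{ij}(0)\neq0.
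\]

\begin{definition}
The pair $(i,j)$ is \emph{light} at $p$ if $k_{ij}>0$, and \emph{heavy} otherwise. For a light pair we set $F_{ij}(u)=\int_0^u\la_{ij}$.\hfill$\Box$
\end{definition}

Being light or equal is an equivalence relation on sheets, and $F_{ij}+F_{jk}=F_{ik}$ within a class. Over points of $D\setminus P$ all pairs are light. The $O(-1)$ condition of \cite{CN} says that all pairs are heavy at the punctures.

Let $U_p^m\subset C$ be the closed disk $|u|\leq m$, for $m=1,\dots,4$. After rescaling $z$, the disks $U_p^4$ are disjoint, and $h_{ij}$ and $F_{ij}/u^{k_{ij}}$ are holomorphic and nowhere zero near $\{|u|\leq4\}$. Lightness and the germ $F_{ij}$ are well defined for a pair of sheets over any point of $U_p^4\setminus\{p\}$.

We use two metrics on $\So$. The first is $g_0=\min_{i\neq j}|\la_{ij}|$. The second is a complete metric $g$ equal to $|du/u|$ on each $U_p^4\setminus\{p\}$. There is $c_0>0$ such that
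\begin{equation}\label{eq:speed}
|\la_{ij}|\geq c_0\,g,\quad\text{except for light pairs over the disks }U_p^2.
\end{equation}

\subsection{Labels and periods}\label{ss:labels}
Fix $x_p\in\partial U_p^1$ for each $p\in D$. For each light pair $(i,j)$ over $x_p$, attach to $\Sio$ an edge from $j$ to $i$ and give it the period $F_{ij}(x_p)$. Call the resulting space $\widehat\Sigma$. A path in $\widehat\Sigma$ has a period, obtained by integrating $\la$ and adding the signed periods of the edges it crosses. We let $\Gamma$ be the group of periods of classes in $H_1(\widehat\Sigma,\Z)$.

\begin{definition}
A \emph{label} at $x\in\So$ is a triple $a=(i,j,Z_a)$, where $i\neq j$ are sheets over $x$, and $Z_a$ is a germ of a primitive of $\la_{ij}$ whose value $Z(a):=Z_a(x)$ is the period of a path in $\widehat\Sigma$ from $j$ to $i$. Labels $a_m=(i_{m-1},i_m,Z_m)$, $1\leq m\leq k$, at the same point are \emph{composable}. If $i_0\neq i_k$, their sum is the label $(i_0,i_k,\sum Z_m)$.\hfill$\Box$
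\end{definition}

If $i_0=i_k$, then $\sum Z_m$ is a constant in $\Gamma$. Under analytic continuation, the labels form a countable covering space of $\So$, on which $Z$ is a local biholomorphism. The triples $(i,j,F_{ij})$ are labels.

Retract $\So$ radially onto the complement of the interiors of the disks $U_p^1$. The \emph{reduced length} of a path in $\So$ is the infimum of the $g$-lengths of paths homotopic to its retraction, relative to the endpoints. The same definition applies in $\widehat\Sigma$, with the attached edges of length one. The \emph{size} of a label $a=(i,j,Z_a)$ is the infimum of the reduced lengths of paths from $j$ to $i$ with period $Z(a)$.

Size is subadditive. It changes by at most $2\ell$ under continuation along a path of reduced length $\ell$, and the labels $(i,j,F_{ij})$ have bounded size. Since $\widehat\Sigma$ retracts onto a compact complex, a loop of reduced length at most $L$ has a homology class of norm $O(L)$. Such loops therefore have $O((1+L)^r)$ distinct periods. It follows that, uniformly in $x$,
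\begin{equation}\label{eq:labels}
\#\{\text{labels at $x$ of size at most }L\}=O((1+L)^r).
\end{equation}
We choose a Hermitian metric on $V$ that is invariant under radial transport in the disks $U_p^1$ and smooth over the complement of their interiors. Transport along a path of reduced length $\ell$ then has norm at most $e^{O(\ell)}$.

\subsection{Walls}\label{ss:walls}
A \emph{$\theta$-label} is a label $a$ with $Z(a)\in e^{\ii\theta}\R_{>0}$. Its \emph{energy} is $|a|=|Z(a)|$. The $\theta$-labels form a $1$-manifold, whose components are the \emph{walls} of phase $\theta$. Energy parametrizes each wall by an open interval. It is also arc length for $|\la_{ij}|$, and the \emph{length} of a segment of a wall always means its increment of energy.

Two $\theta$-labels at $x$ \emph{overlap} if their walls project to the same germ of curve at $x$. Otherwise $x$ is an isolated point of the intersection of the two germs, since these are analytic.

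\begin{lemma}\label{lem:walls}
Let $\theta\notin\Theta$.
\begin{enumerate}
\item If $a_1,\dots,a_k$ are composable $\theta$-labels, the sheets $i_0,\dots,i_k$ are distinct. In particular $k\leq n-1$.
\item Every wall $w$ is parametrized by all of $(0,\infty)$. As $s\to0$, the projection of $w(s)$ converges to a point of $\So$ or to a point $p\in D$. In the second case $w(s)=(i,j,F_{ij})$ for small $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
A repeated sheet would give an element of $\Gamma\cap e^{\ii\theta}\R_{>0}$, which proves (1). For (2), let $s_0\geq0$ be a finite endpoint of the interval of definition. Near $s_0$ the wall has finite $g_0$-length, so its projection converges in $C$. If the limit is in $\So$, the labels converge and the wall extends, unless $s_0=0$. If the limit is $p\in D$, the pair is light by \eqref{eq:speed} and the completeness of $g$. Then $Z=F_{ij}+c$ with $c\in\Gamma$, and $c=e^{\ii\theta}s_0$. Hence $s_0=c=0$.
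\end{proof}

Walls of the second kind are \emph{initial}. We can write $F_{ij}=v^{k_{ij}}$ for a local coordinate $v$. Thus there are finitely many initial walls, and their germs at $p$ rotate continuously with $\theta$. The other walls start at the virtual turning points of \cite{AKT}.

\subsection{Uniform finiteness}\label{ss:finite}
Choose $\varepsilon>0$ so small that, for $0<|u_0|\leq3$, the disk $B(u_0)=\{u_0e^\zeta:|\zeta|\leq\varepsilon\}$ embeds in $U_p^4\setminus\{p\}$. These disks, together with finitely many further closed coordinate disks in $\So$, are the \emph{boxes}. We choose them, and $0<\rho<\varepsilon$, so that every set of $g$-diameter at most $\rho$ lies in the interior of a box. The \emph{cap} at $p$ is the punctured disk $0<|u|\leq3$ in the $u$-plane.

A \emph{level curve} is a set $\{\im(e^{-\ii\theta}Z)=0\}$. In a box, $Z$ may be any primitive of any $\la_{ij}$. In a cap, $Z=F_{ij}+c$ for a light pair and any $c\in\C$.

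We use Gabrielov's theorem \cite{Gab}, see \cite[Theorem 3.14]{BM}: if $Y$ is a relatively compact subanalytic subset of a product $M\times M'$ of real analytic manifolds, then the fibers of $Y\to M$ have a bounded number of connected components.

\begin{lemma}\label{lem:gab}
There is $K$ such that the intersection of two level curves, possibly equal, in the same box or cap has at most $K$ components. For a fixed compact analytic arc in $\So$, the number of components of its intersection with a level curve in a box is also bounded.
\end{lemma}

\begin{proof}
On $B(u_0)$, a primitive of $\la_{ij}$ equals, up to a constant,
\[
u_0^{k_{ij}}H(u_0,\zeta),\qquad H(u_0,\zeta)=\int_0^\zeta e^{k_{ij}\sigma}h_{ij}(u_0e^\sigma)\,d\sigma .
\]
The function $H$ is holomorphic near the closed polydisk $|u_0|\leq3$, $|\zeta|\leq\varepsilon$. A level curve has the form $\{\im(\eta H)=y\}$ with $|\eta|=1$, and $y$ is bounded if the curve is not empty. The same description, without the parameter $u_0$, holds in the other boxes and in the caps. So the intersections are fibers of finitely many relatively compact subanalytic sets. This is also true for a fixed arc, which meets $B(u_0)$ only when $u_0$ is bounded away from zero.
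\end{proof}

Fix $0<\delta\leq c_0\rho/2$, smaller than the $g_0$-distances from $\partial U_p^2$ to $\partial U_p^1$ and to $\partial U_p^3$. A segment of a wall is \emph{short} if its length is at most $\delta$. There are two kinds of short segments.
\begin{itemize}
\item[(L)] The pair is light at some point of the segment lying over $U_p^2$. Then the segment stays in $U_p^3$ and lifts to the cap, where $Z=F_{ij}+c$ for a constant $c$.
\item[(H)] Otherwise, by \eqref{eq:speed}, the segment has $g$-length at most $\rho/2$, and so lies in a box.
\end{itemize}

\begin{lemma}\label{lem:short}
Uniformly in $\theta$:
\begin{enumerate}
\item A short segment has bounded reduced length.
\item A short segment passes through a given point at most $n^2$ times.
\item Two short segments meet without overlapping at a bounded number of points.
\item A short segment crosses a fixed compact analytic arc in $\So$ transversely a bounded number of times.
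\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear in case (H). In case (L), $F_{ij}=v^{k_{ij}}$ moves along a straight segment that avoids zero, so $\arg v$ varies by less than $\pi$. As $\arg(u/v)$ is a bounded function on the cap, $\arg u$ varies by a bounded amount.

A segment of kind (H) lies in a single section of labels over any box containing it. Over a box $B(u_0)$, a segment of kind (L) lies in the at most $n^2$ sections $(i,j,F_{ij}+c)$, with $c$ fixed. Since a label determines its energy, (2) follows. Part (4) follows from Lemma \ref{lem:gab}, after covering the part of the arc in $U_p^3$ by finitely many boxes $B(u_0)$.

For (3), suppose that the segments meet. If both are of kind (H), they lie in one box. If exactly one is, it lies in the box $B(u_0)$ centered at a common point. If both are of kind (L), compare one lift of the first to the cap with the $n!$ lifts of the second. In each case Lemma \ref{lem:gab} applies to a bounded number of pairs of level curves.
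\end{proof}

\section{Energy estimates for trees}\label{s:trees}

This section contains the estimates on which all three theorems rest. They are stated in Proposition \ref{prop:trees} and proven in Section \ref{ss:prooftrees}, after the study of chains in Section \ref{ss:chains}. Throughout, $\theta\notin\Theta$.

\subsection{Trees of walls}

\begin{definition}\label{def:tree}
A \emph{tree} $T$, its \emph{root wall} $w_T$ and its \emph{birth energy} $b(T)$ are defined recursively.
\begin{enumerate}
\item An initial wall is a tree. It is its own root wall and has birth energy zero.
\item Let $T_1,\dots,T_k$ be trees, $k\geq2$, and let $s_m>b(T_m)$. Suppose that the labels $a_m=w_{T_m}(s_m)$ lie over one point, are composable in this order, and do not all overlap. Then $T=((T_1,s_1),\dots,(T_k,s_k))$ is a tree. Its root wall is the wall through $a_1+\dots+a_k$, and $b(T)=s_1+\dots+s_k$.
\end{enumerate}
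For $s>b(T)$, the pair $(T,s)$ is a \emph{truncated tree} of energy $s$.\hfill$\Box$
\end{definition}

We view $(T,s)$ as a rooted graph, directed upward to its root $w_T(s)$. Its leaves lie at $D$, and its edges are segments of walls of total length $s$. At most $n-1$ edges enter each vertex. A \emph{label of} $(T,s)$ is a label on an edge, or a sum of consecutive incoming labels at a vertex.

\begin{proposition}\label{prop:trees}
Let $E\geq0$.
\begin{enumerate}
\item A truncated tree of energy at most $E$ has $O(1+E)$ edges.
\item The number of trees with $b(T)\leq E$ is $e^{O(1+E)}$.
\item The labels of a truncated tree of energy at most $E$ have size $O(1+E)$. Those that are heavy over $U_p^2$ lie within $g$-distance $E/c_0$ of $\partial U_p^2$.
\item The trees with $b(T)\leq E$ have $O((1+E)^{r+1})$ distinct root walls.
\end{enumerate}
\end{proposition}

Part (3) is an analogue, for solitons, of the support property of \cite{KS1}.

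\subsection{Chains}\label{ss:chains}
The difficulty is that near $D$ a wall can interact with other walls at an arbitrarily small cost in energy. Call an edge of a truncated tree \emph{local} if it lies, together with all edges below it, in one disk $U_p^2$. By induction, the labels on local edges have the form $(i,j,F_{ij})$. A \emph{chain} is an upward path in the tree such that, at each of its interior vertices, the incoming edges not on the path are local.

\begin{lemma}\label{lem:chain}
A chain that has length at most $\delta$, or consists of local edges, has at most $4n^6K$ interior vertices.
\end{lemma}

\begin{proof}
The first interior vertex lies in some $U_p^2$, and so the chain stays in $U_p^3$. Adding light labels does not change whether a pair is light or heavy. Hence the chain is light throughout or heavy throughout.

If it is light, lift it to the cap. If it is heavy, its length is at most $\delta$, so by \eqref{eq:speed} it lies in a box $B(u_0)$. On this box choose primitives $G_i$ of the $\la_i$ such that $G_i-G_j=F_{ij}$ for all light pairs. This is possible because $F_{ij}$ is additive on each equivalence class. Extend the notation by setting $F_{ij}=G_i-G_j$ for heavy pairs too.

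In both cases the labels along the chain are $(i,j,F_{ij}+c)$ for \emph{one} constant $c$. Indeed, at each vertex only labels with constant zero are added. Consider the at most $2n^2$ level curves of the functions $F_{ij}+c$ and $F_{ij}$. The incoming labels at a vertex do not all overlap, so the vertex is an isolated point of the intersection of two of these curves. By Lemma \ref{lem:gab}, there are at most $4n^4K$ such points. The point and the outgoing pair $(i,j)$ determine the outgoing energy $|F_{ij}+c|$. Since energy increases strictly along the chain, the same point and pair cannot occur twice.
\end{proof}

\subsection{Proof of Proposition \ref{prop:trees}}\label{ss:prooftrees}

\emph{Part (1).} By Lemma \ref{lem:chain}, the subtree below a local edge has bounded height. It therefore has a bounded number of edges. The edges that are not local form a subtree $T'$ containing the root edge, unless there are none.

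Let $m$ be the number of minimal edges of $T'$. The subtree topped by such an edge joins a point $p\in D$ to the outside of $U_p^2$, so its length exceeds $\delta$. These subtrees are disjoint, and thus $m\leq E/\delta$. Cutting $T'$ at the vertices where it branches divides it into at most $2m$ chains, of total length at most $E$. Cut these into at most $2m+E/\delta$ chains of length at most $\delta$. By Lemma \ref{lem:chain}, $T'$ has $O(1+E)$ vertices. Fewer than $n$ local subtrees are attached at each of them, which proves (1).

\emph{Part (2).} By (1), a tree with $b(T)\leq E$ has at most $M=O(1+E)$ edges. Record the following data:
\begin{itemize}
\item its shape as an ordered rooted tree, in at most $4^{M+1}$ ways;
\item the initial wall at each leaf, in $e^{O(M)}$ ways;
\item the integer $\lfloor\ell_e/\delta\rfloor$ for each non-root edge $e$, where $\ell_e$ is its length. These integers have sum at most $E/\delta$, so there are at most $2^{M+E/\delta}$ possibilities.
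\end{itemize}
Now reconstruct the tree from the leaves upward. Once the trees entering a vertex are known, the recorded integers confine the end of each incoming edge to a known short segment. Two of these segments meet at the vertex without overlapping. By Lemma \ref{lem:short}.(3), this leaves a bounded number of positions for the vertex. By Lemma \ref{lem:short}.(2), each position leaves a bounded number of choices for the energies $s_m$. So the reconstruction involves $e^{O(M)}$ choices in all.

\emph{Part (3).} By (1), the edges can be cut into $O(1+E)$ short segments. The bound on size follows from Lemma \ref{lem:short}.(1) and subadditivity. For the second claim, note that a heavy sum has a heavy summand. We can therefore descend from a heavy label along heavy edges for as long as we remain in $U_p^2$. The edges are light near the leaves, so this path must reach $\partial U_p^2$. Its length is at most $E$, and \eqref{eq:speed} applies.

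\emph{Part (4).} Each such root wall contains the label $w_T(E+1)$, to which (3) applies. If this label is light over $U_p^2$, it lifts to the cap as $(i,j,F_{ij}+c)$. Here $c$ is the period of a loop of reduced length $O(1+E)$, so there are $O((1+E)^r)$ possibilities. Otherwise it lies over a compact set covered by $O(1+E)$ boxes. By \eqref{eq:labels}, there are $O((1+E)^r)$ possible sections over each box.

The level curve of each section has at most $K$ components. On a component, $\re(e^{-\ii\theta}Z)$ is strictly monotone, so its $\theta$-labels belong to a single wall.\hfill$\Box$

\section{Spectral networks}\label{s:networks}

We define spectral networks in Section \ref{ss:def} and solve the consistency equation at a point in Section \ref{ss:vertex}. The existence and growth statements are then proven in Sections \ref{ss:proofexist} and \ref{ss:standard}. We keep the assumption $\theta\notin\Theta$.

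\subsection{Definitions}\label{ss:def}
An \emph{initial datum} is a germ at $s=0$ of a parallel section of $\Hom(V_j,V_i)$ along each initial wall. Since the initial walls rotate continuously with $\theta$, a datum at one phase determines one at all phases by parallel transport. We always use this family.

Consider an assignment of maps $\mu(a)\in\Hom(V_j,V_i)$ to the $\theta$-labels $a=(i,j,Z_a)$. A wall is \emph{active below $E$} if $\mu$ is non-zero at one of its labels of energy at most $E$. We call $\mu$ \emph{energy-finite} if, for each $E$, finitely many walls are active below $E$, and along each wall $\mu$ is left-continuous and parallel outside finitely many energies in $(0,E]$. We write $\mu^+(a)$ for the limit from the right.

Introduce symbols $q^\gamma$, $\gamma\in\C$, with $q^\gamma q^{\gamma'}=q^{\gamma+\gamma'}$, and regard $\mu(a)$ as a block of an endomorphism of $\pi_*V$. At $x\in\So$, the wall through a $\theta$-label arrives along one half-branch, that is, a germ of an arc ending at $x$, and leaves along another. For a half-branch $h$, put
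\[
X_h=\sum_{a\text{ leaves along }h}\mu^+(a)\,q^{Z(a)}-\sum_{a\text{ arrives along }h}\mu(a)\,q^{Z(a)}.
\]
Modulo terms of energy greater than $E$, only finitely many $X_h$ are non-zero. Being analytic, their half-branches have a counterclockwise cyclic order $h_1,\dots,h_l$. We say that $\mu$ is \emph{consistent at $x$} if, modulo such terms and for every $E$,
\begin{equation}\label{eq:consistent}
\exp(X_{h_l})\cdots\exp(X_{h_1})=1.
\end{equation}
The exponentials are polynomials, by Lemma \ref{lem:walls}.(1).

\begin{definition}\label{def:network}
A \emph{spectral network} of phase $\theta$ is an energy-finite assignment $\mu$ that is consistent at every point of $\So$ and, near $s=0$, equals the initial datum on each initial wall and vanishes on each other wall.\hfill$\Box$
\end{definition}

\subsection{The vertex rule}\label{ss:vertex}
Solving \eqref{eq:consistent} is the usual scattering procedure, cf.~\cite{BNR,GMN,IM,Kuw}. We need a form of it with uniform coefficients.

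\begin{lemma}\label{lem:vertex}
An energy-finite $\mu$ is consistent at $x$ if and only if, for every $\theta$-label $a$ at $x$,
\begin{equation}\label{eq:vertex}
\mu^+(a)=\mu(a)+\sum_{k=2}^{n-1}\ \sum_{a_1+\dots+a_k=a}c(a_1,\dots,a_k)\,\mu(a_1)\cdots\mu(a_k).
\end{equation}
The number $c(a_1,\dots,a_k)$ depends only on the cyclic order, with coincidences, of the half-branches of the partial sums $a_l+\dots+a_m$. It is bounded in terms of $n$, and it vanishes if $a_1,\dots,a_k$ all overlap.
\end{lemma}

\begin{proof}
We may work below a fixed energy, with finitely many labels. The component of \eqref{eq:consistent} with label $a$ is $\mu^+(a)-\mu(a)$ plus a sum of products of at least two values of $\mu$ or $\mu^+$. The labels in each product add up to $a$, and so have smaller energy. By induction on energy, there is a unique solution $\mu^+$.

The same induction applies when the $\mu(a)$ are independent non-commuting variables, subject only to the vanishing of non-composable products. It gives \eqref{eq:vertex} with rational coefficients. To compute $c(a_1,\dots,a_k)$, set all variables other than $\mu(a_1),\dots,\mu(a_k)$ equal to zero. The sheets $i_0,\dots,i_k$ are distinct, so only the partial sums $a_l+\dots+a_m$ remain in \eqref{eq:consistent}. Their half-branches have finitely many possible configurations, which gives the bound.

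If all the $a_m$ overlap, so do their partial sums, and there are only two half-branches. Then \eqref{eq:consistent} reads $X_{h_1}+X_{h_2}=0$, that is, $\mu^+=\mu$.
\end{proof}

For two transverse walls with tangent vectors $v_1,v_2$, the group commutator in \eqref{eq:consistent} gives the familiar rule
\begin{equation}\label{eq:sign}
c(a_1,a_2)=\sgn\det(v_1,v_2).
\end{equation}

\subsection{Proof of Theorem \ref{thm:exist}.(i) and Theorem \ref{thm:growth}.(i)--(iii)}\label{ss:proofexist}
Define the weight $\wt(T,s)$ of a truncated tree recursively. For an initial wall, it is the parallel transport of the initial datum to $w_T(s)$. For $T=((T_m,s_m))_m$, it is the parallel transport along the root wall of
\[
c(a_1,\dots,a_k)\,\wt(T_1,s_1)\cdots\wt(T_k,s_k).
\]
Set
\begin{equation}\label{eq:treesum}
\mu(w(s))=\sum_{w_T=w,\ b(T)<s}\wt(T,s).
\end{equation}
By Proposition \ref{prop:trees}.(2), the sum is finite and $\mu$ is energy-finite. Only the initial walls have birth energy zero, so the condition near $s=0$ holds. The difference $\mu^+(a)-\mu(a)$ is the sum of the weights of the trees born at $a$. Grouping these by their incoming labels gives \eqref{eq:vertex}, since the sequences excluded in Definition \ref{def:tree} have coefficient zero. Thus $\mu$ is a spectral network.

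Suppose that $\mu'$ is a different network with the same datum. Let $s_0$ be the infimum of the energies at which the two differ. Energy-finiteness and the condition near $s=0$ give $s_0>0$. By left-continuity, the networks agree at all energies up to and including $s_0$. By \eqref{eq:vertex}, their right limits at energy $s_0$ agree. By energy-finiteness they then agree slightly beyond $s_0$, a contradiction. This proves Theorem \ref{thm:exist}.(i).

Parts (i) and (ii) of Theorem \ref{thm:growth} follow from Proposition \ref{prop:trees}. For $s\leq E$, the weight $\wt(T,s)$ is formed from $O(1+E)$ coefficients, initial values and transports along short segments. Each is bounded, by Lemmas \ref{lem:vertex} and \ref{lem:short}.(1). So $\|\wt(T,s)\|\leq e^{O(1+E)}$, and summing over trees proves (iii).\hfill$\Box$

\begin{remark}\label{rem:transverse}
Outside a further countable set of phases, two walls through a point are transverse unless $f=Z_a/Z_b$ is constant. Indeed, suppose that $f$ is not constant. Its critical points account for countably many phases. Elsewhere $\{f\in\R\}$ is a smooth analytic curve, and a common tangent of the two walls is tangent to it. Then $\theta$ is a critical value of $\arg Z_b$ on this curve, and there are countably many such values.\hfill$\Box$
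\end{remark}

\subsection{Proof of Theorem \ref{thm:exist}.(iii)}\label{ss:standard}
Let $p\in D\setminus P$, and go once counterclockwise around a small circle centered at $p$. Compose the parallel transport of $\pi_*V$ with a factor $\exp(\sum\mu(a))$ at each crossing of initial walls, where $\mu$ is the initial datum. The datum is \emph{flat at $p$} if the result is the identity.

Assume the hypotheses of Theorem \ref{thm:exist}.(iii). We assign zero to pairs of sheets through different points of $\Sigma$ over $p$, and treat each such point separately. If it is unramified there is nothing to do. If it has index $m\geq2$, choose a coordinate $t$ on $\Sigma$ with $z=t^m$. Smoothness gives $\la=(y_0+y_1t+\cdots)\,dz$ with $y_1\neq0$. Hence
\[
F_{ij}=\kappa\,(t_i^{m+1}-t_j^{m+1})+\text{higher order terms},\qquad\kappa\neq0,
\]
where $t_1,\dots,t_m$ are the roots of $t^m=z$. The numbers $t_i^{m+1}$ are the vertices of a regular polygon. Initial walls with the same tangent direction correspond to parallel, equally oriented chords of it. They have no sheet in common, so their factors commute and their mutual order is irrelevant.

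For a suitable $\kappa'\neq0$, the equation $\psi^{(m)}=\kappa'z\psi$ has the formal solutions
\[
t^{-(m-1)/2}\exp(-e^{-\ii\theta}\kappa\,t^{m+1})\,(1+O(t^{-1}))
\]
at infinity. They span a rank one local system on the punctured $t$-plane, with monodromy $(-1)^{m-1}$. Near our point, $V$ is the tensor product of this local system with a vector space.

By the theory of the Stokes phenomenon, see e.g.~\cite{Boa}, the monodromy of the equation is the ordered product of its Stokes factors and its formal monodromy. There is one Stokes factor for each direction in which some $e^{-\ii\theta}\kappa(t_i^{m+1}-t_j^{m+1})$ is positive. It differs from the identity only in the corresponding entries $(i,j)$. These directions and pairs are exactly those of our initial walls. The solutions of the equation are entire, so the product is the identity.

The \emph{standard datum} consists of these entries, tensored with the identity. It is flat. It remains flat as $\theta$ varies, because the tangent directions rotate rigidly.\hfill$\Box$

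\section{Non-abelianization and exceptional phases}\label{s:transport}

In Section \ref{ss:formal} we define the formal parallel transport and bound it uniformly in $\theta$. This bound is used in Section \ref{ss:limits} to pass to the exceptional phases, and in Section \ref{ss:conv} to prove convergence.

\subsection{Formal parallel transport}\label{ss:formal}
Let $\theta\notin\Theta$. Consider paths $\wp$ in $\So$ made of finitely many sides, each a straight segment in some chart. Such a path is \emph{generic} if its endpoints and corners lie on no wall, it is transverse to all walls, and it avoids the points where two walls meet without overlapping. There are countably many walls. So, by Sard's theorem, each homotopy class with endpoints off the walls contains a generic path.

Moreover, every homotopy class, with any endpoints, contains a path that is generic for all but countably many $\theta$. Indeed, choose the sides not to lie in any of the countably many curves $\{Z_a/Z_b\in\R\}$ with $Z_a/Z_b$ non-constant. These curves then meet the path in countably many points, and each $\arg Z_a$ has countably many critical values on the sides.

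The \emph{abelian transport} along a path acts on sheet $i$ by the transport of $V$ multiplied by $q^{\int\la_i}$. Where $\mu$ is parallel, $\mu(a)q^{Z(a)}$ is parallel for the abelian transport. For generic $\wp$, let $F(\wp,\theta)$ be the ordered product of the abelian transport and of the jumps
\[
\exp\Big(\sum_a\pm\mu(a)q^{Z(a)}\Big)
\]
at the crossing points. The sum runs over the $\theta$-labels at the point, and the sign is positive when $\wp$ crosses the wall from right to left.

This product is understood through its expansion into monomials $Mq^\gamma$. Each monomial involves a finite sequence of crossed labels, of some total energy $\epsilon$, and
\begin{equation}\label{eq:strip}
|\gamma-e^{\ii\theta}\epsilon|\leq L(\wp):=\int_\wp\max_i|\la_i|.
\end{equation}
Finitely many monomials have $\epsilon\leq E$. We therefore obtain a series $F(\wp,\theta)=\sum_\gamma M_\gamma q^\gamma$ with finitely many exponents in each bounded set. It is multiplicative under concatenation.

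\begin{proposition}\label{prop:transport}
Let $t_0=A+1$, with $A$ as in Theorem \ref{thm:growth}.
\begin{enumerate}
\item $\sum_\gamma\|M_\gamma\|e^{-t_0|\gamma|}$ is bounded by a constant that depends on $\wp$ but not on $\theta$.
\item $F(\wp,\theta)$ depends only on the homotopy class of $\wp$ in $\So$.
\item If the datum is flat at $p$, then $F(\wp,\theta)=1$ for a loop $\wp$ encircling $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:short}.(4), each wall crosses $\wp$ at most $O(1+E)$ times below energy $E$, with a constant depending on $\wp$. By Theorem \ref{thm:growth}.(iii), the sum $\sigma=\sum\|\mu(a)\|e^{-t_0|a|}$ over all crossed labels is then bounded uniformly in $\theta$. The norms of the transports of $V$ between consecutive crossings have bounded product. Hence the sum of $\|M\|e^{-t_0\epsilon}$ over all monomials is $O(e^\sigma)$, and (1) follows from \eqref{eq:strip}.

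For (2), fix a homotopy through paths with $L(\wp)<L_0$. Let $F_E$ be the finite product that uses only labels of energy at most $E$. Those with $\mu\neq0$ project to a finite analytic graph. Perturb the homotopy so that it passes the vertices of this graph one at a time. The product $F_E$ does not change when a crossing slides along an edge, or when two crossings cancel, because the jumps are parallel. When the path passes a vertex, \eqref{eq:consistent} shows that $F_E$ changes only by monomials with $\re(e^{-\ii\theta}\gamma)\geq E-L_0$. Letting $E\to\infty$ proves (2).

For (3), fix $E$. By Lemma \ref{lem:walls}.(2) and \eqref{eq:treesum}, near $p$ the graph consists only of the germs of initial walls, carrying the initial datum. Shrink the loop to a small circle around $p$ with a tail. Since $p\notin P$, the forms $\la_i$ are bounded near $p$, so $L(\wp)$ stays bounded independently of $E$. We have $F_{ij}=G_i-G_j$ with $G_i=\int_0^u\la_i$. Thus $F_E$ along the circle is the conjugate, by $\operatorname{diag}(q^{G_i})$, of the product that defines flatness. It equals the identity, and we conclude as in (2).
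\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}.(ii)}\label{ss:limits}
We use Hardt's triviality theorem in the following form, see \cite[4.11]{vdDM}. Given finitely many compact subanalytic subsets of $\R\times C$, finitely many points divide $\R$ into open intervals $I$ with this property: some homeomorphism of $I\times C$, commuting with the projection to $I$, takes the part of each subset over $I$ to a product.

We treat the limit from above; the other is identical. Fix a path $\wp$ that is generic for all but countably many phases. Fix $R>0$ and put $E=R+L(\wp)+1$. By \eqref{eq:strip}, the coefficients $M_\gamma$ with $|\gamma|\leq R$ involve only truncated trees of energy less than $E$.

\emph{Step 1: finitely many patches.} By Proposition \ref{prop:trees}.(3) and \eqref{eq:labels}, the labels of all these trees, for all phases, lie in the interiors of finitely many \emph{patches}. A patch is a section of labels over a box, or a section of light labels over a closed sector of some $U_p^3$. Let $Q_\nu$ be the domain of a patch and $Z_\nu$ its function. In the second case $Z_\nu=F_{ij}+c$, which extends continuously to $p$ and is subanalytic. With $\theta$ restricted to a compact interval around $\theta_0$, the sets
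\[
Y_\nu(J)=\{(\theta,x):\ x\in Q_\nu,\ Z_\nu(x)\in e^{\ii\theta}J\},\qquad J=[0,E],\ \{0\},\ \{E\},
\]
are therefore compact and subanalytic.

\emph{Step 2: stabilization.} Apply Hardt's theorem to these sets, and to the constant families given by the points of $D$, the $Q_\nu$ and their boundaries, and the sides, corners and endpoints of $\wp$. We obtain an interval $I=(\theta_0,\theta_0+\eta)$ of triviality. Choose $\theta_1\in I\setminus\Theta$ for which $\wp$ is generic. There is then an isotopy $H_\theta$ of $C$, $\theta\in I$, with $H_{\theta_1}=\mathrm{id}$, that carries the fiber of each set over $\theta_1$ to its fiber over $\theta$.

Continue labels along the tracks $\theta\mapsto H_\theta(x)$. This identifies the $\theta_1$-labels of energy less than $E$ in the interiors of the patches with the corresponding $\theta$-labels. The identification respects sums, initial walls, overlaps and cyclic orders of half-branches. By continuity, it also respects the orientations of walls.

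For $\theta\in I\setminus\Theta$, it therefore gives a bijection between the truncated trees of energy less than $E$ at the two phases. By Lemma \ref{lem:vertex}, corresponding weights are related by parallel transport. The crossings with $\wp$ correspond too, with the same order and signs. Finally, a monomial does not change when its crossings slide, since the jumps are parallel. Hence the $M_\gamma$ with $|\gamma|\leq R$ are the same for all $\theta\in I\setminus\Theta$ at which $\wp$ is generic. As $R$ is arbitrary, this defines $F(\wp,\theta_0^+)$.

\emph{Step 3: properties of the limit.} The exponents of $F(\wp,\theta_0^+)$ lie within distance $L(\wp)$ of the ray $e^{\ii\theta_0}\R_{\geq0}$. The bound in Proposition \ref{prop:transport}.(1) passes to the limit by Fatou's lemma. By \eqref{eq:strip}, each coefficient of a product of two transports involves only exponents of bounded modulus. So multiplicativity also passes to the limit, as do Proposition \ref{prop:transport}.(2) and (3).

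For any $E$, let $W$ be the union of the fibers of the $Y_\nu([0,E])$ over $\theta_0$. It is a finite union of points and of arcs of walls of phase $\theta_0$. By compactness, the fibers over nearby phases lie in any given neighborhood of $W$. If $\wp$ avoids $W$, then $F(\wp,\theta_0^+)$ is therefore the abelian transport, up to terms with $|\gamma|\geq E-L(\wp)$.

Suppose instead that $\wp$ meets $W$ only at a point $x$, where $Z_\nu(x)\neq0$ for all patches containing $x$. At nearby phases, all crossings of energy less than $E$ are continuations of $\theta_0$-labels at $x$. Sliding them to $x$ shows that, up to the same error, the transport has a single jump at $x$. This jump has the form $1+\sum\xi_\gamma q^\gamma$ with $\gamma\in e^{\ii\theta_0}\R_{>0}$.\hfill$\Box$

\subsection{Proof of Theorem \ref{thm:conv}}\label{ss:conv}
For both ordinary and resolved networks, every exponent lies within distance $L=L(\wp)$ of the ray $e^{\ii\theta}\R_{\geq0}$. If $\re(e^{\ii\theta}/\hbar)>t_0$, it follows that
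\[
|e^{-\gamma/\hbar}|\leq e^{L/|\hbar|+t_0L}\,e^{-t_0|\gamma|}.
\]
Proposition \ref{prop:transport}.(1), or its limit, gives absolute and locally uniform convergence. Absolutely convergent series can be multiplied term by term. So the sums are multiplicative and homotopy invariant, and they define a local system on $\So$. By Proposition \ref{prop:transport}.(3), its monodromy is trivial around each point where the datum is flat.\hfill$\Box$

\section{Cubic differentials and exponential growth}\label{s:cubic}

This section proves Theorem \ref{thm:growth}.(iv), and we keep its hypotheses. The point is that there is no cancellation in \eqref{eq:treesum}, so that it suffices to construct many trees.

\subsection{Signs of trees}
Let $\omega=e^{2\pi\ii/3}$, and number the sheets locally by $\Z/3$ so that $\la_k=\omega^k\la_0$. Call the pairs $(k,k+1)$ \emph{positive} and the pairs $(k,k-1)$ \emph{negative}. This distinction is globally well defined. Since $V=\C$, the multiplicities are numbers.

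\begin{lemma}\label{lem:signs}
A tree has weight $1$ if its root pair is positive, and weight $-1$ if it is negative.
\end{lemma}

\begin{proof}
Near a zero of $\varphi$, choose $z$ with $e^{-3\ii\theta}\varphi=z\,dz^3$. The initial walls of type $(i,j)$ lie at $\frac43\arg z\equiv-\arg(\omega^i-\omega^j)$ modulo $2\pi$. Going counterclockwise from $\arg z=0$, we meet the pairs
\[
(0,1),\ (2,1),\ (2,0),\ (1,0),\ (1,2),\ (0,2),\ (0,1),\ (2,1).
\]
The substitution $z\mapsto\ii z$, $t\mapsto-\ii t$ preserves the equation $\psi'''=\kappa'z\psi$ and multiplies all its normalized formal solutions by the same scalar. So the standard datum takes one value $s_+$ on positive walls and one value $s_-$ on negative walls.

Let $E_{ij}$ be the matrix units and put $B=1+s_+E_{01}+s_-E_{21}$. Let $Q$ be the monodromy of $\pi_*V$, given by $Qe_k=e_{k+1}$. Taken two at a time, the walls contribute $B$, $Q^{-1}BQ$, $Q^{-2}BQ^2$ and $B$. As $Q^3=1$, flatness says that $(QB)^4=1$. The matrix $QB$ acts by
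\[
e_2\mapsto e_0\mapsto e_1\mapsto e_2+s_+e_1+s_-e_0,
\]
so its minimal polynomial is $x^3-s_+x^2-s_-x-1$. This divides $x^4-1$, and the quotient must be $x+1$. Hence $s_+=1$ and $s_-=-1$, which proves the lemma for initial walls.

A vertex has two incoming edges. If their pairs are $(k,k+1)$ and $(k+1,k+2)$, the sum is negative. The tangent vectors then satisfy $v_2\in\omega^{-1}\R_{>0}v_1$, so $c=-1$ by \eqref{eq:sign}. If the pairs are $(k,k-1)$ and $(k-1,k-2)$, the sum is positive, $v_2\in\omega\R_{>0}v_1$, and $c=1$. In both cases the two incoming weights have product $1$, and the lemma follows by induction.
\end{proof}

By Lemma \ref{lem:signs} and \eqref{eq:treesum}, $N_\theta(E)$ is exactly the number of trees with $b(T)<E$.

\subsection{Proof of Theorem \ref{thm:growth}.(iv)}
Identify a pair of given sign with its first sheet. Walls then become straight lines in the closed connected translation surface $(\Sigma,(1-\omega^{\pm1})\la)$. By Lemma \ref{lem:walls}.(2), there is no saddle connection in their direction. On a closed translation surface, every infinite ray in such a direction is dense \cite[Theorem 1.8]{MT}. In particular, the initial walls of each sign are dense.

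We claim that there is $R$ with the following property. Every wall segment of length one contains, in its interior, a label $a_1$ such that $a_1,a_2$ are composable and transverse for some label $a_2$ of energy at most $R$ on an initial wall.

Indeed, take $a_2$ of the same sign as $a_1$. Its first sheet is then the image of the first sheet of $a_1$ under a deck transformation. So we are asking that the segment cross, within length $R$, a fixed dense ray that makes an angle of $2\pi/3$ with it. For some $\eta>0$, every segment of length one contains a subsegment of length $\eta$ at distance at least $\eta$ from the zeros of $\la$. These subsegments form a compact family. The ray crosses the interior of each of them, and crossing before a given length is an open condition. The claim follows by compactness.

Now let $T$ be a tree with birth energy $b$. Apply the claim to the two segments of its root wall with energies in $(b,b+1)$ and $(b+1,b+2)$. We obtain two distinct trees whose first incoming tree is $T$, both with birth energy less than $b+R+2$. Starting from an initial wall and iterating $m$ times gives $2^m$ distinct trees with birth energy less than $m(R+2)$. Therefore
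\[
N_\theta(E)\geq2^{\lfloor E/(R+2)\rfloor}\qquad(E>0),
\]
which proves Theorem \ref{thm:growth}.(iv).\hfill$\Box$

\begin{remark}
By Theorem \ref{thm:growth}.(ii), these exponentially many trees share polynomially many root walls. So the largest multiplicity of a single wall also grows exponentially with the energy.\hfill$\Box$
\end{remark}

\end{document}
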